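\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}
\def\R{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\A{{\mathcal A}}
\def\E{{\mathcal E}}
\def\N{{\mathcal N}}
\def\la{\langle}
\def\ra{\rangle}
\def\pa{\partial}
\def\im{\operatorname{Im}}

\title{The fixed angle scattering and backscattering problems in a three dimensional layered medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove global uniqueness for the fixed angle scattering problem and the backscattering problem in $\R^3$, when the background contains a penetrable horizontal layer. Every bounded measurable sound speed anomaly, lying below a homogeneous layer thicker than itself, is determined by the reflections of plane waves with one incident direction. It is also determined by its backscattering data. The layer may be arbitrarily weak and far from the anomaly, and no smallness, sign, genericity or geometric condition is imposed on the sound speed. We prove similar results for potentials, and show that the surface response to a single impulsive plane wave determines a layered potential with simple resonances together with any compactly supported perturbation inside it. The proofs continue the data analytically around the resonances of the layer. The case with no layer remains open.
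\end{abstract}

\tableofcontents

\section{Introduction}

The fixed angle scattering problem asks whether a medium is determined by its response, at all frequencies, to plane waves with a single direction. The backscattering problem allows every incident direction but records only the wave returning to the source. In both, the data and the unknown depend on the same number of variables, and uniqueness is a longstanding question. Rakesh and Salo \cite{RS20a,RS20b} showed that plane waves from two opposite directions determine a potential. They pointed out that in geophysics one has a single wave and access to one side of the medium, and that the unknown of most interest is often the velocity, which is harder to recover.

We solve these one-sided problems, for velocities and for potentials, when the unknown is a compactly supported perturbation of a layered medium and lies in a suitable range of depths.

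\subsection{The scattering problems}

Write $x\in\R^3$ as $x=(y,z)$, where $z\in\R$ is the depth. Let $e=(0,0,1)$ and let $S_+$ be the set of unit vectors $\omega$ with $\omega\cdot e>0$. We study
\[
(-\Delta+V_0+V-k^2)u=0\qquad\text{in }\R^3
\]
in two cases. All coefficients are real, bounded and measurable, and $L>0$.
\begin{itemize}
\item {\bf The velocity case.} Here $V_0=-k^2\mu\,1_{[0,L]}(z)$, for a constant $\mu>-1$ with $\mu\neq0$, and $V=-k^2m(x)$ with $\inf m>-1$. This corresponds to $c^{-2}\pa_t^2-\Delta$ with $c^{-2}=1+\mu1_{[0,L]}+m$.
\item {\bf The potential case.} Here $V_0=q_0(z)$, the support of $q_0$ has convex hull $[0,L]$, and $V=p(x)$. This corresponds to $\Box+q_0+p$, where $\Box=\pa_t^2-\Delta$.
\end{itemize}
The unknown $m$ or $p$ vanishes outside a cylinder $\Omega=\{|y|<R,\ z_1<z<z_2\}$, with $R$ arbitrary. We call $\Omega$
\[
\text{\emph{buried} if }\ L\le z_1<z_2<z_1+L,\qquad\quad
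\text{\emph{embedded} if }\ 0<z_1<z_2<L .
\]
In the velocity case $\Omega$ will always be buried.

Let $f_\pm(z,\kappa)$ be the solutions of $-f''+V_0f=\kappa^2f$ with $f_+=e^{i\kappa z}$ for $z\ge L$ and $f_-=e^{-i\kappa z}$ for $z\le0$. Put
\[
W(\kappa)=f_+f_-'-f_+'f_-,\qquad
\phi_\zeta(x)=e^{i\xi\cdot y}f_+(z,\kappa),\quad \zeta=(\xi,\kappa)\in\CC^3 .
\]
These functions are entire in their parameters. In the velocity case they also depend on $k$, and we write $W(\kappa;k)$ when this matters. On a buried $\Omega$ we simply have $\phi_\zeta=e^{i\zeta\cdot x}$. The zeros of $W$ are the resonances of the layer.

Let $G(k)=(-\Delta+V_0-k^2)^{-1}$ for $k$ in the open first quadrant, with boundary values taken from that quadrant. For an operator $K$ on $L^2(\Omega)$ define
\[
T(K)=V(I+KV)^{-1},\qquad \la f,h\ra=\int_\Omega fh\,dx .
\]
The scattering amplitude is
\[
a(k,\theta,\omega)=\la T(G(k))\phi_{k\omega},\phi_{k\theta}\ra,\qquad \theta,\omega\in S_+ .
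\]
It is defined for all but countably many $k>0$ (see subsection \ref{ss:main}), and the exceptions are understood to be omitted. Up to a known non-zero factor, $a$ is the far field in the upward direction $-\theta$ of the wave scattered by $V$, when the incident wave is $e^{ik\omega\cdot x}$. Thus sources and receivers are both above the layer.

Fix a non-empty open interval $\mathcal I\subset(0,\infty)$ and a non-empty open set $\mathcal O\subset S_+$. A subscript $1$ or $2$ will refer to one of two perturbations of the same layer.

\begin{theorem}[Fixed angle data for a velocity]\label{thm:vel}
Consider the velocity case with $\Omega$ buried, and fix $\omega\in S_+$. If $a_1(k,\theta,\omega)=a_2(k,\theta,\omega)$ for $k\in\mathcal I$ and $\theta\in\mathcal O$, then $m_1=m_2$.
\end{theorem}

In the potential case we assume that
\begin{equation}\label{eq:S}
\text{all but finitely many zeros of $W$ are simple.}
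\end{equation}
This is a condition on the layer alone. It holds if $q_0$ is a non-zero constant on $[0,L]$. For any profile $q_0$, in particular a smooth one, it holds for all but countably many multiples of $q_0$. Both facts are proved in subsection \ref{ss:zeros}.

\begin{theorem}[Fixed angle data for a potential]\label{thm:pot}
Consider the potential case, with \eqref{eq:S}, and with $\Omega$ buried or embedded. If $a_1(k,\theta,e)=a_2(k,\theta,e)$ for $k\in\mathcal I$ and $\theta\in\mathcal O$, then $p_1=p_2$.
\end{theorem}

For a bounded $q$ supported in a horizontal slab, let $U^\pm$ solve
\begin{equation}\label{eq:U}
(\Box+q)U^\pm=0\ \text{ in }\R^3\times\R,\qquad U^\pm=\delta(t\mp z)\ \text{ for }t\ll0 .
\end{equation}
The injectivity of the map
\begin{equation}\label{eq:geo}
q\ \mapsto\ U^+|_{z=0},
\end{equation}
for $q$ supported in $z\ge0$, is the geophysics problem listed as open in \cite[Section 1.1]{RS20a}. In the next result the layer is also unknown.

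\begin{cor}[Surface data from one plane wave]\label{cor:geo}
The map \eqref{eq:geo} is injective on the set of all potentials $q_0(z-b)+p(y,z-b)$, where $b\ge0$, $L>0$, $q_0$ satisfies \eqref{eq:S}, and $p$ has compact support in $0<z<L$.
\end{cor}

\begin{theorem}[Backscattering data]\label{thm:back}
Let $\Omega$ be buried, and consider either the velocity case or the potential case with \eqref{eq:S}. If $a_1(k,\theta,\theta)=a_2(k,\theta,\theta)$ for $k\in\mathcal I$ and $\theta\in\mathcal O$, then the two perturbations are equal.
\end{theorem}

Any bounded region is buried for a sufficiently thick layer placed above it, however weak or distant. So both problems have a positive answer for backgrounds arbitrarily close, in the supremum norm, to the homogeneous one. We do not settle them for the homogeneous background itself, which has none of the resonances we use. Since we rely on analytic continuation, we also obtain no stability estimate and no result for a finite observation time.

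\subsection{Earlier work and the method}

For the fixed angle problem with a potential, uniqueness is known for the zero potential \cite{BLM89}, for small or generic potentials \cite{St92}, and under reflection symmetry or horizontal control \cite{RS20a,RS20b}. For a velocity, it is known near a constant \cite{Ro02,MPS21}, and Oksanen, Rakesh and Salo \cite{ORS26} showed that a constant velocity is distinguished from every other smooth one. For backscattering there are results for generic potentials \cite{ER89,St92}, angularly controlled potentials \cite{RU14} and nearly constant velocities \cite{SU97}. Recently Hu, Zhang, Zheng and Zou \cite{HZZZ26} recovered the support of a potential from either set of data, under hypotheses which include a sign condition near its boundary.

The work closest to Corollary \ref{cor:geo} is that of Sacks and Symes \cite{SS85}, who proved injectivity of the linearized problem at a layered medium. Romanov \cite{Ro02} treated the nonlinear problem for coefficients analytic in $y$. For perturbed stratified media with the full scattering matrix as data, see \cite{GR99,CJ00}.

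Our starting point is that $G(k)$ has a logarithmic branch point at each resonance of the layer. Equality of the data persists on every sheet, so it persists when integer multiples of the corresponding residues are added to $G(k)$. A growth estimate replaces the integers by complex numbers. The resonances are dense enough, by a theorem of Zworski \cite{Zw87}, for the residues to span a large explicit space of kernels. Each of these kernels acts like an additional known scatterer in the experiment. For a potential this supplies the plane wave from below, and we finish with the Carleman argument of \cite{RS20a}, which adapts the method of Bukhgeim and Klibanov \cite{BK81}. For a velocity we let $k\to0$ and reach a statement about products of harmonic functions. Low frequency reductions of this kind go back to Lavrentiev and were used for a single measurement in \cite{LU15}. Here the point is to produce a harmonic polynomial of every degree from one wave.

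We use the following notation throughout. The symbol $\oint$ is the mean value over $\vartheta$ in the unit circle of $\R^2$, and $\Sigma_k=\{\zeta\in\CC^3:\zeta\cdot\zeta=k^2\}$. For $k\ne0$ this is a connected complex manifold. A holomorphic function on it is zero if it vanishes on $k\mathcal O$ or, when $k=i\tau$, at the points $(\xi,i\sqrt{\tau^2+|\xi|^2})$ with $\xi\in\R^2$. We identify Hilbert--Schmidt operators on $L^2(\Omega)$ with their kernels.

\section{Proofs for the scattering problems}

\subsection{The main proposition}\label{ss:main}

With $z_>=\max(z,z')$ and $z_<=\min(z,z')$, define the kernels
\[
g(\kappa)=\frac{f_+(z_>,\kappa)f_-(z_<,\kappa)}{W(\kappa)},\qquad
g_0(\kappa)=\frac{ie^{i\kappa|z-z'|}}{2\kappa},\qquad
J=J_0\big(\sqrt{k^2-\kappa^2}\,|y-y'|\big),
\]
where $J_0$ is the Bessel function. The kernel $J$ is entire in $(k,\kappa)$. Locally uniformly in $k$, it is of exponential type in $\kappa$ and is bounded on the imaginary $\kappa$ axis. The resolvent identity gives $g-g_0=O(|\kappa|^{-3})$ as $\kappa\to i\infty$. So, for a path $\gamma$ from $k$ to $i\infty$ which avoids the zeros of $W$ and ends along the imaginary axis, we may define
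\begin{equation}\label{eq:G}
G_\gamma(k)=\frac{e^{ik|x-x'|}}{4\pi|x-x'|}-\frac1{2\pi}\int_\gamma J\,(g-g_0)\,\kappa\,d\kappa\ \in L^2(\Omega\times\Omega).
\end{equation}
Moving the initial point of $\gamma$ makes this a holomorphic germ in $k$. If $k=i\tau$ with $\tau$ large and $\gamma$ is vertical, the Fourier transform in $y$ shows that $G_\gamma(k)=G(k)$.

Let $Z$ be the zero set of $kW(k)W(-k)$ in the potential case, and of $kW(k;k)W(-2i/L;k)$ in the velocity case. It is discrete, since $W(i\tau;i\tau)\neq0$ for large $\tau$ and $W(\kappa;0)=-2i\kappa$. A \emph{branch} at $k_0\notin Z$ is a germ of the form
\[
K(k)=G_\gamma(k)+\sum_{j=1}^N t_jR_j(k),\qquad t_j\in\CC,
\]
where $R_j(k)$ is the residue of $\kappa\mapsto\kappa Jg(\kappa)$ at a zero $\kappa_j(k)$ of $W$. A change of $\gamma$ adds finitely many such residues. By Lemma \ref{lem:zeros}, each residue continues along every path in $\CC\setminus Z$. Covering a path by finitely many discs, on each of which one germ $G_\gamma$ is holomorphic, we see that branches continue along every path in $\CC\setminus Z$ and remain branches.

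In particular $G$ continues across the points $k>0$ outside $Z$. Since $I+G(i\tau)V$ is invertible for large $\tau$, the amplitude is meromorphic in $k$ on a neighborhood of the closed first quadrant with $Z$ removed. It is holomorphic in $\theta,\omega\in\Sigma_1$. Hence the hypothesis of each theorem extends to $k=i\tau$, $\tau$ large, and all $\theta\in\Sigma_1$. For fixed angle data this says
\begin{equation}\label{eq:H}
\big\la (T_1-T_2)(G(k))\,\phi_{k\omega},\phi_\zeta\big\ra=0,\qquad \zeta\in\Sigma_k,\quad k=i\tau,\quad \tau\text{ large}.
\end{equation}
We will prove Theorems \ref{thm:vel} and \ref{thm:pot} using only \eqref{eq:H}.

For $k\notin Z$, let $\E(k)$ be the closed linear span in $L^2(\Omega\times\Omega)$ of all the residues. The affine space
\[
\A(k)=G_\gamma(k)+\E(k)
\]
does not depend on $\gamma$ and consists of symmetric kernels. Let $\A^\circ(k)$ be the set of $K\in\A(k)$ for which $I+KV_1$ and $I+KV_2$ are invertible. It is the complement of the zero set of a holomorphic function. So, if non-empty, it is open, dense and connected.

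\begin{prop}[Main proposition]\label{prop:main}
Let $v(k)$ and $\varphi(k)$ be entire functions with values in $L^2(\Omega)$. Suppose that
\begin{equation}\label{eq:pair}
\big\la (T_1(K)-T_2(K))v(k),\varphi(k)\big\ra=0
\end{equation}
when $k=i\tau$, $\tau$ is large and $K=G(k)$. Then \eqref{eq:pair} holds for all $k\notin Z$ and all $K\in\A^\circ(k)$.
\end{prop}

The next proposition shows that $\A(k)$ is large. Define
\begin{equation}\label{eq:E}
E(\kappa)=J\,e^{i\kappa(z+z')}=\oint e^{i(s\vartheta,\kappa)\cdot x}\,e^{i(-s\vartheta,\kappa)\cdot x'},\qquad s^2=k^2-\kappa^2 .
\end{equation}

\begin{prop}\label{prop:span}
Let $k\notin Z$, and assume \eqref{eq:S} in the potential case.
\begin{itemize}
\item[(a)] If $\Omega$ is buried and $k^2$ is real, then $E(\kappa)\in\E(k)$ for every $\kappa\in\CC$.
\item[(b)] In the potential case with $\Omega$ embedded, $\A(k)=\A(-k)$.
\end{itemize}
\end{prop}

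These are proved in subsections \ref{ss:pmain} and \ref{ss:pspan}. Let $\N(k)$ be the space of $v\in L^2(\Omega)$ such that
\begin{equation}\label{eq:N}
\la T_1(K)v,\phi_\zeta\ra=\la T_2(K)v,\phi_\zeta\ra\qquad\text{for all }\zeta\in\Sigma_k,\ K\in\A^\circ(k).
\end{equation}
Proposition \ref{prop:main}, with $\varphi=\phi_{k\theta}$ and $\theta\in\Sigma_1$, shows that \eqref{eq:H} implies
\begin{equation}\label{eq:HN}
\phi_{k\omega}\in\N(k)\qquad\text{for all }k\notin Z .
\end{equation}

\begin{cor}\label{cor:new}
Suppose $\Omega$ is buried, $k\notin Z$, $k^2$ is real and $v\in\N(k)$. Then
\begin{equation}\label{eq:new}
\big\la (T_1(K)-T_2(K))\,E(\kappa)T_1(K)v,\phi_\zeta\big\ra=0,\qquad \kappa\in\CC,\ \zeta\in\Sigma_k,\ K\in\A^\circ(k).
\end{equation}
For either sign, if $\la T_1(K)v,e^{\pm ikz}\ra\ne0$ for some $K\in\A^\circ(k)$, then $e^{\pm ikz}\in\N(k)$.
\end{cor}

\begin{proof}
The derivative of $T(K)$ in the direction $E=E(\kappa)$ is $-TET$. So differentiating \eqref{eq:N} gives $\la T_1ET_1v,\phi_\zeta\ra=\la T_2ET_2v,\phi_\zeta\ra$. By \eqref{eq:E} and \eqref{eq:N} we have $ET_1v=ET_2v$, which proves \eqref{eq:new}. Finally $E(\pm k)T_1v=\la T_1v,e^{\pm ikz}\ra e^{\pm ikz}$. If this coefficient is non-zero for one $K$, it is non-zero for a dense set of $K$, and the last claim follows by continuity.
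\end{proof}

\subsection{Proof of Theorem \ref{thm:vel}}

We may assume $m_1\neq0$. Take $k=i\tau$ with $\tau>0$ small, so that $k\notin Z$ and $V_j=\tau^2m_j$. Let $G_0=(4\pi|x-x'|)^{-1}$. The maximum principle gives $e^{-C\tau|x-x'|}G_0\le G(i\tau)\le G_0$. Hence, in operator norm,
\begin{equation}\label{eq:low}
T_j(G(i\tau))=\tau^2m_j-\tau^4m_jG_0m_j+o(\tau^4),\qquad \tau\to0 .
\end{equation}
We will use the positivity of the Newtonian energy $I_0:=\la G_0m_1,m_1\ra>0$.

Let $\ell_\vartheta(x)=i\vartheta\cdot y-z$. Recall that the $2n+1$ Fourier coefficients of $\vartheta\mapsto\ell_\vartheta^n$ form a basis of the homogeneous harmonic polynomials of degree $n$.

\medskip
\emph{Step 1: $e^{-\tau z}$ and $e^{\tau z}$ belong to $\N(i\tau)$ for all small $\tau$.} Suppose that, along a sequence $\tau\to0$,
\[
\la T_1(K)e^{-\tau\omega\cdot x},e^{\mp\tau z}\ra=0\qquad\text{for both signs and all }K\in\A^\circ(i\tau).
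\]
Differentiate at $K=G(i\tau)$ in the direction $E(i\sigma)$, $\sigma>0$, divide by $\tau^4$ and let $\tau\to0$. We get $\oint|\la m_1,e^{\sigma\ell_\vartheta}\ra|^2=0$, so $m_1$ annihilates all harmonic polynomials. Then \eqref{eq:low} gives
\[
0=\lim\tau^{-4}\la T_1(G(i\tau))e^{-\tau\omega\cdot x},e^{\mp\tau z}\ra=\tfrac16|\omega\pm e|^2\la m_1,|x|^2\ra-I_0
\]
for both signs. This is impossible, because $|\omega+e|\ne|\omega-e|$ and $I_0\neq0$. So, by \eqref{eq:HN} and Corollary \ref{cor:new}, for each small $\tau$ at least one of $e^{\mp\tau z}$ is in $\N(i\tau)$. By the same corollary so is the other, since $T_1$ is symmetric and
\[
\la T_1(G(i\tau))e^{-\tau z},e^{\tau z}\ra=\tau^2\la m_1,1\ra-\tau^4I_0+o(\tau^4)\neq0 .
\]

\emph{Step 2: polynomials of every degree.} Let $\mathcal H$ be the space of polynomials $h$ with
\[
\la (m_1-m_2)h,e^{i\zeta\cdot x}\ra=0\qquad\text{for all }\zeta\in\Sigma_0 .
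\]
Say that $n$ \emph{occurs} if $\mathcal H$ contains a polynomial of degree exactly $n$ whose top homogeneous part is harmonic. We show that every $n\ge0$ occurs.

Write $T_j=T_j(G(i\tau))$. Suppose $\la(T_1-T_2)h_\tau,\phi_\zeta\ra=0$ on $\Sigma_{i\tau}$ and $h_\tau$ tends to a polynomial $h$ in $L^2(\Omega)$. Then $h\in\mathcal H$, by \eqref{eq:low}. By Step 1, the functions
\[
v_0=\cosh\tau z,\qquad v_1=\tau^{-1}\sinh\tau z
\]
are in $\N(i\tau)$. So $1,z\in\mathcal H$, and $0$ and $1$ occur. Next expand
\[
E(i\sigma)=\sum_{l\ge0}\sigma^lE_l,\qquad E_l=P_l+\tau^2P_l'+O(\tau^4).
\]
The kernel $P_l'$ is a homogeneous polynomial of degree $l+2$ in $(x,x')$, and
\[
P_l(x,x')=\frac1{l!}\oint\big(\ell_\vartheta(x)+\ell_{-\vartheta}(x')\big)^l .
\]
By \eqref{eq:new} we may take for $h_\tau$ any scalar multiple of $E_lT_1v_0$ or $E_lT_1v_1$. Hence $P_lF\in\mathcal H$ for $F=m_1$ and $F=zm_1$.

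Let $r\le\infty$ be the least degree of a homogeneous harmonic polynomial not annihilated by both $m_1$ and $zm_1$. Suppose $n\ge r$. For one of the two choices of $F$, the trigonometric polynomial $F_r(\vartheta)=\la F,\ell_{-\vartheta}^r\ra$ is non-zero, and its degree is at most $r$. Then $P_{n+r}F$ has degree at most $n$, and its part of degree $n$ is
\[
\frac1{n!\,r!}\oint F_r(\vartheta)\,\ell_\vartheta^n .
\]
This is harmonic, and non-zero because $r\le n$. So $n$ occurs.

It remains to treat $2\le n<r$. In this case $P_nm_1=0$. Also $m_1$ annihilates $z^2$ and the harmonic polynomials of degree at most $2$, hence all polynomials of degree at most $2$. By \eqref{eq:low},
\[
\tau^{-4}E_nT_1v_0\ \to\ P_nF+P_n'm_1,\qquad F=\tfrac12z^2m_1-m_1G_0m_1 .
\]
The degree of $P_n'm_1$ is at most $n-1$. Since $\la F,1\ra=-I_0$, the top part of the limit is $-(I_0/n!)\oint\ell_\vartheta^n\neq0$. So $n$ occurs.

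\medskip
\emph{Step 3: conclusion.} Suppose $\Phi(\zeta)=\la m_1-m_2,e^{i\zeta\cdot x}\ra$ is not identically zero. Then $\Phi=(\zeta\cdot\zeta)^n\Psi$ for some $n\ge0$, where $\Psi$ is entire and not identically zero on the irreducible cone $\Sigma_0$. Choose $h\in\mathcal H$ of degree $n$ with harmonic top part $h_n$. On $\Sigma_0$ we have
\[
0=h(-i\pa_\zeta)\Phi=n!\,h_n(-2i\zeta)\,\Psi(\zeta).
\]
So $h_n$ vanishes on $\Sigma_0$ and is divisible by $\zeta\cdot\zeta$, which is impossible for a non-zero harmonic polynomial. Hence $m_1=m_2$. \qed

\subsection{Proof of Theorem \ref{thm:pot} and Corollary \ref{cor:geo}}

By \eqref{eq:HN}, $f_+(\cdot,k)\in\N(k)$ for $k\notin Z$. We first show that
\begin{equation}\label{eq:second}
\big\la (T_1-T_2)(G(k))\,f_+(\cdot,-k),\phi_\zeta\big\ra=0,\qquad\zeta\in\Sigma_k,
\end{equation}
for $k=i\tau$ with $\tau$ large. If $\Omega$ is embedded this is immediate, as Proposition \ref{prop:span}(b) gives $\N(k)=\N(-k)$.

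Let $\Omega$ be buried. By analytic continuation it is enough to prove \eqref{eq:second} for those $k>0$ outside $Z$ with $G=G(k)\in\A^\circ(k)$. Put $f=e^{ikz}$ and $F_j=T_j(G)f$. By \eqref{eq:N}, $\la F_1,\bar f\ra=\la F_2,\bar f\ra$. If this number is non-zero, Corollary \ref{cor:new} gives \eqref{eq:second}. If it is zero we use the optical theorem. We have $F_j=p_ju_j$ with $u_j=f-GF_j$, and $\la F_j,\bar u_j\ra$ is real, so $\la(\im G)F_j,\bar F_j\ra=0$. By separation of variables,
\[
\im G=\frac14\int_{\lambda<k^2}J_0\big(\sqrt{k^2-\lambda}\,|y-y'|\big)\,d\Pi_\lambda(z,z'),
\]
where $\Pi$ is the spectral resolution of $-\pa_z^2+q_0$. This is a superposition of non-negative rank one kernels, including $\phi_\zeta(x)\overline{\phi_\zeta(x')}$ for $\zeta\in kS_+$ with a positive weight. Therefore $(\im G)\bar F_j=0$, and $\la\bar F_j,\phi_\zeta\ra=0$ on $kS_+$, hence on $\Sigma_k$. The first fact gives $\bar F_j=p_j(\bar f-G\bar F_j)$, that is, $\bar F_j=T_j(G)\bar f$. The second then gives \eqref{eq:second}.

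Now let $k=i\tau$ with $\tau$ large. Since $f_-(\cdot,k)$ is a linear combination of $f_+(\cdot,\pm k)$, the functions $F^\pm=(T_1-T_2)(G(k))f_\pm(\cdot,k)$ annihilate $\phi_\zeta$ for all $\zeta\in\Sigma_k$. So the Fourier transform of $F^\pm$ in $y$, at $\xi\in\R^2$, annihilates every solution of
\[
-f''+q_0f=\kappa^2f,\qquad \kappa=i\sqrt{\tau^2+|\xi|^2}.
\]
For $z>z_2$ the kernel $g(\kappa)$ is such a solution as a function of $z'\in(z_1,z_2)$. Thus $G(k)F^\pm=0$ for $z>z_2$, and by unique continuation $G(k)F^\pm=0$ outside $\overline\Omega$. By \eqref{eq:laplace} below and the uniqueness of the Laplace transform, $U_1^\pm=U_2^\pm$ outside $\overline\Omega\times\R$. Lemma \ref{lem:two} gives $p_1=p_2$, and Theorem \ref{thm:pot} is proved.

For Corollary \ref{cor:geo}, use \eqref{eq:laplace} on the measurement plane and let $|y|\to\infty$. The term containing $G$ tends to zero, so the data determine the reflection coefficient of $q_0(\cdot-b)$ at $k=i\tau$ for large $\tau$. By the Borg--Marchenko theorem they determine $q_0(\cdot-b)$. Translate so that the layer is $[0,L]$ and the data are given on $z=-b$, and choose an embedded $\Omega$ containing both supports. Equality of the data means that $G(k)F^+=0$ on $z=-b$. Taking the Fourier transform in $y$ gives \eqref{eq:H} with $\omega=e$, so $p_1=p_2$. \qed

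\subsection{Proof of Theorem \ref{thm:back}}

Fix $k=i\tau\notin Z$ with $\tau$ large. Proposition \ref{prop:main}, with $v=\varphi=\phi_{k\theta}$, gives
\begin{equation}\label{eq:diag}
\la T_1(K)\phi_\zeta,\phi_\zeta\ra=\la T_2(K)\phi_\zeta,\phi_\zeta\ra,\qquad (K,\zeta)\in\A^\circ(k)\times\Sigma_k .
\end{equation}
Put $A_j(K,\zeta)=\la T_j(K)e^{ikz},\phi_\zeta\ra$. Differentiating \eqref{eq:diag} in the direction of the rank one kernel $E(k)=e^{ik(z+z')}$, we obtain $A_1^2=A_2^2$. These are holomorphic functions on a connected set, so either $A_1\equiv A_2$ or $A_1\equiv-A_2$.

Suppose $A_1\equiv-A_2$. Then \eqref{eq:diag} at $\zeta=ke$ shows that $A_1(K,ke)=0$ for every $K$. Differentiate this at the real kernel $K=G(k)$ in the direction $E(\kappa)$, where $\kappa=i\sqrt{\tau^2+s^2}$ and $s>0$. Since $T_1(G(k))e^{-\tau z}$ is real, \eqref{eq:E} gives
\[
\oint\big|A_1\big(G(k),(s\vartheta,\kappa)\big)\big|^2=0 .
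\]
Hence $A_1(G(k),\cdot)=0=A_2(G(k),\cdot)$ on $\Sigma_k$.

So \eqref{eq:H} holds with $\omega=e$ in both cases, and the result follows from the two preceding subsections. \qed

\subsection{Proof of Proposition \ref{prop:main}}\label{ss:pmain}

Let $\det_2$ be the regularized determinant, and define
\[
D(K,k)=\det\nolimits_2(I+KV_1)\,\det\nolimits_2(I+KV_2)\,\big\la(T_1(K)-T_2(K))v(k),\varphi(k)\big\ra .
\]
This extends to an entire function on $L^2(\Omega\times\Omega)\times\CC$; see \cite{GK69}. Call a branch $K$ \emph{null} if $D(K(k),k)\equiv0$. Continuation preserves this property, and $G$ is null, so there is a null branch at every $k_0\notin Z$. We claim that if $K$ is null at $k_0$ and $R$ is one of the residues, then $K+tR$ is null for all $t\in\CC$. By induction this makes every branch null. The values of the branches are dense in $\A(k_0)$, so the proposition follows.

Let $R$ belong to the zero $\kappa(k)$. Continue $K$ and $R$ along the path given by Lemma \ref{lem:zeros}(b), to a small punctured disc about $k_*$. Choose a point $k_1\neq k_*$ close to $k_*$, and a path from $k_1$ to $i\infty$ which avoids the zeros of $W$ at the parameter $k_*$. After shrinking the disc, we may use this path as the final part of $\gamma$ in \eqref{eq:G}. On the remaining part, from $k$ to $k_1$, the only nearby pole of the integrand is $\kappa(k)$. Therefore
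\[
K(k)=K_*(k)+\frac1{2\pi}R(k)\log\big(k-\kappa(k)\big)+\sum_{j=1}^Nt_jR_j(k),
\]
where $K_*$ and $R$ are single valued on the punctured disc. By Lemma \ref{lem:zeros}(a), there is an integer $M\ge1$ such that $R_1,\dots,R_N$ return to themselves after $M$ turns about $k_*$. Let $\nu\ge1$ be the order of the zero of $k-\kappa(k)$ at $k_*$. After $nM$ turns, $K$ has become $K+inM\nu R$. Hence
\[
D\big(K(k)+tR(k),k\big)=0\qquad\text{for }t\in iM\nu\,\mathbb Z .
\]

The kernel $R(k)$ is a finite sum of products of a smooth kernel in $(y,y')$ with a rank one kernel in $(z,z')$, so it is of trace class. By Lemma \ref{lem:det}, the left side is $e^{ct}$ times an entire function of $t$ of exponential type zero, for some $c\in\CC$. By Jensen's formula, such a function cannot vanish on an arithmetic progression unless it is identically zero. So $K+tR$ is null for every $t$, and continuing back to $k_0$ proves the claim. \qed

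\subsection{Proof of Proposition \ref{prop:span}}\label{ss:pspan}

Fix $k$ and note that $V_0$ is real. All but finitely many zeros of $W$ are simple, by \eqref{eq:S} or Lemma \ref{lem:zeros}. Let $\kappa_j$ be the simple zeros off the imaginary axis. They lie in the open lower half plane and are symmetric under $\kappa\mapsto-\bar\kappa$. By \cite{Zw87} (see also \cite{Fr97}), $W$ has $2Lr/\pi+o(r)$ zeros in $|\kappa|\le r$, and only $o(r)$ of them lie outside any given pair of sectors about the real axis. So the $\kappa_j$ in the right half plane have density $L/\pi$, in the sense of Lemma \ref{lem:carlson}.

At $\kappa_j$ the solutions $f_\pm$ are proportional, so the residue is a non-zero multiple of
\[
Jf_+(z,\kappa_j)f_+(z',\kappa_j).
\]
Let $\Lambda$ be a bounded linear functional on $L^2(\Omega\times\Omega)$ which vanishes on $\E(k)$.

(a) The function $H(\kappa)=\Lambda(E(\kappa))$ is entire of exponential type, vanishes at each $\kappa_j$, and satisfies
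\[
|H(i\sigma)H(-i\sigma)|\le Ce^{2(z_2-z_1)\sigma},\qquad\sigma>0 .
\]
Since $z_2-z_1<L$, Lemma \ref{lem:carlson} gives $H\equiv0$. As $\Lambda$ was arbitrary, $E(\kappa)\in\E(k)$.

(b) Stone's formula in one dimension (see \cite[Chapter 2]{DZ19}) reads
\begin{equation}\label{eq:stone}
g(\kappa)-g(-\kappa)=\frac{2i\kappa\,N(\kappa)}{W(\kappa)W(-\kappa)},\qquad
N(\kappa)=\sum_\pm f_\pm(z,\kappa)f_\pm(z',-\kappa).
\end{equation}
It shows that $N$ is even and that $JN(\kappa_j)$ is a multiple of the residue at $\kappa_j$. So $H(\kappa)=\Lambda(JN(\kappa))$ vanishes at $\pm\kappa_j$, and those of these points in the right half plane have density $2L/\pi$. For $0\le z\le L$ and $\sigma\ge1$, the Volterra equations for $f_\pm$ give
\[
|f_+(z,i\sigma)|\le Ce^{-\sigma z},\qquad |f_+(z,-i\sigma)|\le Ce^{\sigma(2L-z)},\qquad |f_-(z,\pm i\sigma)|\le Ce^{\sigma z}.
\]
Hence $|H(\pm i\sigma)|\le Ce^{2L'\sigma}$ with $L'=\max(L-z_1,z_2)<L$. Lemma \ref{lem:carlson} gives $H\equiv0$, so $JN(\kappa)\in\E(k)$ for all $\kappa$.

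Let $\gamma_0$ be a path from $-k$ to $k$ which avoids the zeros of $W(\kappa)W(-\kappa)$, and let $\gamma'$ be $\gamma_0$ followed by $\gamma$. Since
\[
\frac1{2\pi}\int_{-k}^kJg_0\,\kappa\,d\kappa=\frac{i\sin k|x-x'|}{2\pi|x-x'|},
\]
formula \eqref{eq:G} gives
\[
G_\gamma(k)-G_{\gamma'}(-k)=\frac1{2\pi}\int_{\gamma_0}Jg(\kappa)\,\kappa\,d\kappa .
\]
Replacing $\gamma_0$ by $-\gamma_0$, traversed backwards, changes this integral only by residues. Averaging over the two paths, we see that modulo $\E(k)$ the right side equals
\[
\frac1{4\pi}\int_{\gamma_0}J\,\big(g(\kappa)-g(-\kappa)\big)\,\kappa\,d\kappa ,
\]
which is in $\E(k)$ by \eqref{eq:stone}. As $\E(k)=\E(-k)$, this proves (b). \qed

\section{Lemmas for the scattering problems}

\subsection{The resonances of the layer}\label{ss:zeros}

\begin{lemma}\label{lem:zeros}
In the velocity case the zeros of $W(\cdot\,;k)$ are simple for $k\notin Z$. In both cases, each zero $\kappa(k)$, given near a point $k_0\notin Z$, has the following properties.
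\begin{itemize}
\item[(a)] It continues holomorphically along every path in $\CC\setminus Z$. Each continuation returns to itself after finitely many small turns about a point of $Z$, which in the velocity case we take to be non-zero.
\item[(b)] It can be continued along some path in $\CC\setminus Z$ to a punctured neighborhood of a point $k_*$, across which it extends holomorphically, with $\kappa(k_*)=k_*$ and $\kappa(k)\not\equiv k$. For $k$ near $k_*$ it is the only zero near $k_*$. In the velocity case $k_*\ne0$.
\end{itemize}
\end{lemma}

\begin{proof}
In the potential case the zeros do not depend on $k$, and we take $k_*=\kappa$. In the velocity case let $k\neq0$ and put
\[
\eta^2=\kappa^2+\mu k^2,\qquad \mathsf c=\cos(\eta L/2),\qquad \mathsf s=\sin(\eta L/2).
\]
Solving the equation in the layer gives
\[
W=-2e^{i\kappa L}\,(\eta\mathsf s+i\kappa\mathsf c)\,(\mathsf c-i\kappa\mathsf s/\eta).
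\]
The two factors have no common zero, since $\mathsf c^2+\mathsf s^2=1$. A zero with $\eta=0$ has $\kappa=-2i/L$. At any other zero, the $\kappa$ derivative of the vanishing factor is
\[
\frac{i+\kappa L/2}{\mathsf c}\quad\text{for the first factor},\qquad
-\frac{i+\kappa L/2}{\eta\mathsf s}\quad\text{for the second}.
\]
So only $\kappa=-2i/L$ can be a multiple zero. This proves the first claim, and also \eqref{eq:S} for a constant layer.

For a suitable choice of $\sqrt\mu$, each zero with $k\notin Z$ lies on one of the two curves, parametrized by $\eta$,
\begin{equation}\label{eq:curves}
\sqrt\mu\,k=\frac\eta{\mathsf c},\quad \kappa=i\sqrt\mu\,k\,\mathsf s,\qquad\text{or}\qquad
\sqrt\mu\,k=\frac\eta{\mathsf s},\quad \kappa=-i\sqrt\mu\,k\,\mathsf c .
\end{equation}
On both curves $\eta\,dk/d\eta=k(1-iL\kappa/2)$ and $\eta\,d\kappa/d\eta=\kappa+iL\mu k^2/2$. Hence
\[
\frac{d\kappa}{dk}=\frac{2\kappa+iL\mu k^2}{k\,(2-iL\kappa)} .
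\]
The right side is bounded for large $|\kappa|$ when $k$ stays in a compact subset of $\CC\setminus\{0\}$. So a zero cannot escape to infinity along a path of finite length in that set. This gives the continuation in (a). It also shows that, near a non-zero point of $Z$, the zero is a root of a Weierstrass polynomial. This gives the rest of (a).

On the curves \eqref{eq:curves} we have $\kappa=k$ when $\mathsf s=-i/\sqrt\mu$, respectively $\mathsf c=i/\sqrt\mu$. Each equation has solutions with $|\eta|$ arbitrarily large. At these, the square of the denominator in \eqref{eq:curves} is $1+1/\mu\neq0$, so $k$ is finite and large. Choose a solution $\eta_*$ for which $k_*=k(\eta_*)$ differs from $0$ and $-2i/L$. Then $k_*$ is a simple zero of $W(\cdot\,;k_*)$. Join the initial value of $\eta$ to a point near $\eta_*$, avoiding the countable set where $k(\eta)\in Z\cup\{\infty\}$. The image of this path proves (b), where $\kappa(k)\not\equiv k$ because $Z$ is discrete.
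\end{proof}

The next lemma only serves to show that \eqref{eq:S} is a mild condition.

\begin{lemma}
Let $q_0\neq0$ be real, bounded and compactly supported. For all but countably many $\lambda$, the Wronskian $W(\kappa,\lambda)$ of the potential $\lambda q_0$ has only simple zeros in $\kappa$.
\end{lemma}

\begin{proof}
Otherwise the analytic set $\{W=\pa_\kappa W=0\}\subset\CC^2$ contains an irreducible curve on which $\lambda$ is not constant. On it $\pa_\lambda W=0$ as well. The curve is not a line $\kappa=\text{const}$, because $W(\kappa,0)=-2i\kappa$. By a theorem of Tsuji \cite{Ts44}, the projection of such a curve to the $\kappa$ plane omits at most a set of capacity zero. So the curve contains a point $(i\tau,\lambda)$ with $\tau>0$. There
\[
\lambda\int q_0|f_+|^2\,dz=-\int\big(|f_+'|^2+\tau^2|f_+|^2\big)\,dz<0 .
\]
Thus $\lambda$ and $f_+$ are real, and $\pa_\lambda W=\int q_0f_+f_-$ is a non-zero multiple of $\int q_0f_+^2\neq0$. This is a contradiction.
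\end{proof}

\subsection{Two facts about entire functions}

\begin{lemma}\label{lem:carlson}
Let $\kappa_j$ be distinct points in the right half plane with density $d/\pi$. By this we mean that, for each $\epsilon>0$, there are $dr/\pi+o(r)$ of them in $\{|\kappa|\le r,\ |\arg\kappa|<\epsilon\}$. Suppose $H$ is entire of exponential type, vanishes at the $\kappa_j$, and satisfies $|H(i\sigma)H(-i\sigma)|\le Ce^{2d'\sigma}$ for $\sigma>0$, with $d'<d$. Then $H\equiv0$.
\end{lemma}

\begin{proof}
If $H\not\equiv0$, Carleman's formula for the right half plane \cite[Chapter 1]{Bo54} gives
\[
\sum_{1<|\kappa_j|<r}\operatorname{Re}\frac1{\kappa_j}\le\frac1{2\pi}\int_1^r\Big(\frac1{\sigma^2}-\frac1{r^2}\Big)\log|H(i\sigma)H(-i\sigma)|\,d\sigma+O(1)\le\frac{d'}\pi\log r+O(1).
\]
The left side is at least $(d/\pi-o(1))\log r$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:det}
Let $A$ be Hilbert--Schmidt and $B$ be of trace class, and put
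\[
d(t)=e^{t\operatorname{tr}B}\det\nolimits_2(I+A+tB).
\]
Then $d(t)$ and $d(t)(I+A+tB)^{-1}$ are entire functions of exponential type zero.
\end{lemma}

\begin{proof}
Write $A=A_0+A_1$, with $\|A_0\|<1$ and $A_1$ of finite rank. Then $I+A+tB=(I+A_0)(I+C)$, where $C=C_0+tC_1$ with $C_0,C_1$ of trace class, and $d(t)$ is a constant multiple of $\det(I+C)$. Both $|\det(I+C)|$ and $\|\det(I+C)(I+C)^{-1}\|$ are at most $\prod_j(1+s_j(C))$, where the $s_j$ are the singular values \cite[Chapters IV, V]{GK69}. By Ky Fan's inequality, this product is at most
\[
\prod_j\big(1+s_j(C_0)\big)^2\,\prod_j\big(1+|t|s_j(C_1)\big)^2=e^{o(|t|)} . \qedhere
\]
\end{proof}

\subsection{Two plane waves and bounded potentials}

Suppose $|q|\le M$ and $q$ is supported in $|z|\le b$. We construct $U^\pm=\delta(t\mp z)+u^\pm$ in \eqref{eq:U} by the Neumann series. The forward fundamental solution of $\Box$ in $\R^3\times\R$ is a positive measure, so the series is dominated by the one for the potential $-M1_{[-b,b]}(z)$. That problem is one dimensional, and Gronwall's inequality applies to it. We find that $u^\pm$ is a function supported in $t\ge\max(\pm z,-b)$, with $|u^\pm|\le Ce^{Ct}$.

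Now let $q=q_0+p$ and $k=i\tau$ with $\tau$ large. The operator $-\Delta+q_0+\tau^2$ is injective on bounded functions, so comparison with the case $p=0$ gives
\begin{equation}\label{eq:laplace}
\int_\R e^{-\tau t}U^\pm\,dt=\frac{2\tau}{W(k)}\Big(f_\pm(\cdot,k)-G(k)\,T(G(k))f_\pm(\cdot,k)\Big).
\end{equation}

For smooth compactly supported potentials the next lemma is contained in \cite[Theorem 1.2]{RS20a}. We follow the argument given there, and check that it needs only boundedness.

\begin{lemma}\label{lem:two}
Let $q_1,q_2$ be bounded and supported in a horizontal slab. Suppose that, for $x$ outside some ball, $q_1=q_2$ and $U_1^\pm=U_2^\pm$ for both signs and all $t$. Then $q_1=q_2$.
\end{lemma}

\begin{proof}
After a dilation the ball is $|x|\le1/2$. Let $B$ be the unit ball and $Q=B\times(-7,7)$. We use the weight $\psi$ constructed in \cite[Section 2.3, Lemmas 3.1 and 3.2]{RS20a}. It is strongly pseudoconvex for $\Box$ near $\overline Q$. There are $c\in\R$, $\epsilon>0$ and $T'\in(1,7)$ such that, on $\overline Q$, we have $\psi\ge c+\epsilon$ where $t=z$, and $\psi\le c$ where $|t|\ge T'$. Moreover
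\[
h(\sigma):=\sup_{x\in B}\int_{-7}^7e^{2\sigma(\psi(x,t)-\psi(x,z))}\,dt\ \to\ 0\qquad\text{as }\sigma\to\infty .
\]
The Carleman estimate \cite[Theorem 1]{Ta96} and the energy estimate \cite[Lemma 3.5]{RS20a} together give, for $\beta\in C_c^\infty(Q)$ and large $\sigma$,
\begin{equation}\label{eq:carl}
\int_Be^{2\sigma\psi(x,z)}\big|\pa_z[\beta(y,z,z)]\big|^2dx+\sigma^3\int_Qe^{2\sigma\psi}|\beta|^2\le C\int_Qe^{2\sigma\psi}|\Box\beta|^2 .
\end{equation}
By mollification this holds for every $\beta\in H^1$ with compact support in $Q$ and $\Box\beta\in L^2$.

Put $\tilde q=q_1-q_2$, $w^\pm=U_1^\pm-U_2^\pm$ and $\alpha(x,t)=w^+(x,t)-w^-(x,-t)$. We have
\begin{equation}\label{eq:w}
(\Box+q_1)w^\pm=-\tilde q\,\delta(t\mp z)-\tilde q\,u_2^\pm .
\end{equation}
The singular terms cancel in $\alpha$, so $(\Box+q_1)\alpha=\tilde qF$ with $F$ locally bounded. Thus $\Box\alpha\in L^2_{loc}$. Since $\alpha=0$ for $|x|>1/2$, and every light ray enters this region, propagation of regularity \cite[Theorem 26.1.4]{Ho85} gives $\alpha\in H^1_{loc}$. Also $w^+=\alpha1_{\{t>z\}}$, so
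\[
\Box w^+=(\Box\alpha)1_{\{t>z\}}+2\,\pa_z[\alpha(y,z,z)]\,\delta(t-z);
\]
this identity is a direct computation for smooth $\alpha$ and follows in general by mollification. Comparing it with \eqref{eq:w}, we get $2\pa_z[\alpha(y,z,z)]=-\tilde q$.

Apply \eqref{eq:carl} to $\beta=\chi(t)\alpha$, where $\chi\in C_c^\infty(-7,7)$ equals $1$ on $[-T',T']$. We have
\[
|\Box\beta|\le C(|\beta|+|\tilde q|)+C1_{\{|t|\ge T'\}}(|\alpha|+|\alpha_t|),
\]
and the term in $\beta$ is absorbed for large $\sigma$. This leaves
\[
(1-Ch(\sigma))\int_Be^{2\sigma\psi(x,z)}|\tilde q|^2\,dx\le Ce^{2\sigma c}.
\]
So $\|\tilde q\|_{L^2}^2\le Ce^{-2\sigma\epsilon}$ for all large $\sigma$, and $\tilde q=0$.
\end{proof}

\end{document}
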